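\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bc}{\mathbf c}
\newcommand{\cU}{\mathcal U}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\sL}{\mathsf L}
\newcommand{\va}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\textbf{A sharp {\L}ojasiewicz--Simon inequality at every level of the Yamabe functional on bounded domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On any bounded smooth domain of $\R^n$, $n\ge3$, and near any level $r$, the Yamabe functional satisfies $|Y_\Omega(u)-r|\le C\|Y_\Omega'(u)\|_{H^{-1}}^{(n-2)/(n-1)}$ for all normalized nonnegative $u$. No bubble parameter appears in the inequality, no nondegeneracy is assumed, and bubbles may cluster, form towers or approach the boundary. The exponent is optimal in every dimension. Consequently the Palais--Smale levels, and in particular the energies of positive solutions, form a discrete set. Degenerate configurations are treated by continuing the reduced energy to complex neck lengths, where it is quasianalytic.
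\end{abstract}

\section{Introduction}

Near a critical point $x_0$, a real analytic function obeys
\[
|f(x)-f(x_0)|\le C|\nabla f(x)|^{1+\gamma_0}\qquad\text{for some }\gamma_0\in(0,1].
\]
This is the gradient inequality of {\L}ojasiewicz \cite{L}, which Simon \cite{Si} carried over to elliptic variational problems. It is local, and it says nothing about almost critical points that concentrate. We prove an inequality that remains valid under concentration for
\[
Y_\Omega(u)=\frac{\|u\|^2}{\|u\|_{L^{p+1}}^2},\qquad \|u\|^2=\int_\Omega|\nabla u|^2,\qquad u\in H_0^1(\Omega)\setminus\{0\}.
\]
Here $\Omega\subset\R^n$ is a bounded, connected, smooth domain, $n\ge3$, and
\[
p=\frac{n+2}{n-2},\qquad \gamma=\frac{n-2}2,\qquad \theta=\frac{n-2}{n-1}.
\]

It is convenient to use also
\[
I(u)=\frac12\|u\|^2-\frac1{p+1}\int_\Omega|u|^{p+1},\qquad \Gamma(u)=\|I'(u)\|_{H^{-1}}.
\]
If $u\ge0$ and $\|u\|_{L^{p+1}}=1$, then $Y_\Omega'(u)=-2(\Delta u+Y_\Omega(u)u^p)$, and $\tilde u=Y_\Omega(u)^{\gamma/2}u$ satisfies
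\begin{equation}\label{YI}
I(\tilde u)=\tfrac1nY_\Omega(u)^{n/2},\qquad \Gamma(\tilde u)=\tfrac12Y_\Omega(u)^{\gamma/2}\|Y_\Omega'(u)\|_{H^{-1}}.
\end{equation}
The bubbles are
\[
U_{a,\mu}(x)=c_0\Big(\frac{\mu}{\mu^2+|x-a|^2}\Big)^\gamma,\qquad c_0=[n(n-2)]^{\gamma/2}.
\]
Write $U=U_{0,1}$, $U_i=U_{a_i,\mu_i}$ and $E_0=\frac1n\int_{\R^n}U^{p+1}$, and let $PU_i$ be the projection of $U_i$ to $H_0^1(\Omega)$. With $d(x)=\operatorname{dist}(x,\pa\Omega)$, put
\[
d_i=d(a_i),\qquad H_i=\Big(\frac{\mu_i}{d_i}\Big)^{n-2},\qquad
\Lambda_{ij}=\Big(\frac{\mu_i}{\mu_j}+\frac{\mu_j}{\mu_i}+\frac{|a_i-a_j|^2}{\mu_i\mu_j}\Big)^{-\gamma}.
\]
We use Struwe's theorem \cite{St} in the form given in \cite{BC}. If a sequence $u\ge0$ has $I(u)\to E$ and $\Gamma(u)\to0$, then along a subsequence
\begin{equation}\label{struwe}
\Big\|u-u_\infty-\sum_{i=1}^\ell PU_i\Big\|\to0,\qquad H_i\to0,\qquad \Lambda_{ij}\to0\quad(i\ne j),
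\end{equation}
where $u_\infty\ge0$ is a critical point of $I$ and $E=I(u_\infty)+\ell E_0$.

The closest earlier work is that of Jin, Xiong and Zhou \cite{JXZ}. They consider normalized $u\in W^{2,q}$, $q>n$, comparable to $d$ and close to such a configuration at level $r_\infty$. They assume that $d_i\ge\delta_0$ and that $-u^{-p}\Delta u$ is uniformly close to $r_\infty$. With $\mathfrak G=\|\Delta u+r_\infty u^p\|_{L^{2n/(n+2)}}$, they prove
\[
-C\Big(\mathfrak G^2+\sum\Lambda_{ij}+\sum\mu_i^{n-2}\Big)\le Y_\Omega(u)-r_\infty\le C\Big(\mathfrak G^2+\sum\mu_i^{n-2}\Big)\qquad\text{if }u_\infty=0.
\]
For $u_\infty>0$ they prove $Y_\Omega(u)-r_\infty\le C\mathfrak G^{1+\gamma_0}$, together with a lower bound involving the $\mu_i$ and $\Lambda_{ij}$. These estimates build on Brendle \cite{Br} and are motivated by critical fast diffusion \cite{JX}. Note that
\[
\|Y_\Omega'(u)\|_{H^{-1}}+|Y_\Omega(u)-r_\infty|\le C\mathfrak G .
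\]
Thus a bound with exponent at most one has content only if it is stated for the gradient $Y_\Omega'(u)$ itself, as ours is.

Inequalities near simple bubble trees in dimension two are due to Malchiodi--Rupflin--Sharp \cite{MRS} and Rupflin \cite{Ru}. Discreteness of energies across bubbling is proved in restricted energy ranges in \cite{Ru} for harmonic maps and by Waldron--Yin \cite{WY} for Yang--Mills connections. Quantitative forms of \eqref{struwe} on $\R^n$ are in \cite{FG,DSW}. For the Brezis--Nirenberg problem, Chen--Kim--Wei \cite{CKW} found the exponent $\frac{n-2}{n-1}$ in stability estimates for one bubble near $\pa\Omega$, and they left the case of several such bubbles open.

Our main result has no parameter terms and no hypothesis on the configuration.

\begin{thm}\label{main}
For every $r>0$ there are $\delta,C>0$ such that
\begin{equation}\label{LS}
|Y_\Omega(u)-r|\le C\,\|Y_\Omega'(u)\|_{H^{-1}}^{\frac{n-2}{n-1}}
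\end{equation}
whenever $u\in H_0^1(\Omega)$, $u\ge0$, $\|u\|_{L^{p+1}}=1$ and $|Y_\Omega(u)-r|<\delta$.

If $I$ has a nondegenerate positive critical point $u_\infty$, then no larger exponent is possible at the level $r$ with $\frac1nr^{n/2}=I(u_\infty)+E_0$. Such domains exist for every $n\ge3$.
\end{thm}

By \eqref{LS}, no level other than $r$ in $(r-\delta,r+\delta)$ carries a nonnegative Palais--Smale sequence. This gives the following.

\begin{cor}
Every bounded interval contains only finitely many levels of nonnegative Palais--Smale sequences of $Y_\Omega$. In particular, the positive solutions of $-\Delta u=u^p$ in $\Omega$, $u=0$ on $\pa\Omega$, have only finitely many energies below any given bound.
\end{cor}

Also, along a curve of normalized nonnegative functions with $\frac{d}{dt}Y_\Omega\le-c\|Y_\Omega'\|_{H^{-1}}^2$, integrating \eqref{LS} shows that the energy approaches its limit at the rate $O(t^{-(n-2)/n})$. Since $\theta<1$, the inequality does not by itself give convergence of the curve.

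When a regular component is present, the gradient also controls the parameters. Put
\[
\cE=\sum_iH_i+\sum_{i\ne j}\Lambda_{ij}+\sum_id_i\mu_i^\gamma .
\]

\begin{thm}\label{second}
Let $u_\infty>0$ be a critical point of $I$, possibly degenerate. Let $\ell\ge1$, $\delta_0>0$ and $E=I(u_\infty)+\ell E_0$. There are $\delta,C>0$ and $\gamma_0\in(0,1]$ such that every $u\ge0$ with $\|u-u_\infty-\sum_{i=1}^\ell PU_i\|+\cE<\delta$ satisfies
\[
\cE\le C\,\Gamma(u)^{\frac{n-2}{n-1}}.
\]
If moreover all $d_i\ge\delta_0$, then
\[
\cE\le C\,\Gamma(u),\qquad -C\,\Gamma(u)\le I(u)-E\le C\,\Gamma(u)^{1+\gamma_0}-\cE/C .
\]
\end{thm}

In view of \eqref{YI}, this theorem and formula \eqref{energy} below contain the two-sided energy-gap bounds of \cite{JXZ}, with a weaker norm and without their pointwise hypotheses. We do not revisit their estimates for the orthogonal remainder.

The main difficulty occurs when $u_\infty=0$ and the bubbles are interior and separated. The leading term of the reduced energy is then the quadratic form of the Green--Robin matrix of Bahri--Li--Rey \cite{BLR}. This form can degenerate, and we have no information on the later terms. We show instead that the reduced energy belongs to a quasianalytic class of the kind introduced by Ilyashenko \cite{Il} for Dulac maps; see also \cite{KRS}. A curve selection argument in that class gives the inequality.

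Section~\ref{s2} constructs the approximate critical points, and Section~\ref{s3} compares their energies. Section~\ref{s4} uses Pohozaev identities to analyze the bubbles that the gradient does not control directly. Section~\ref{s5} treats the quasianalytic case, and Section~\ref{s6} proves the theorems.

\section{Construction of finite-dimensional surfaces}\label{s2}

We work along sequences, omit the sequence index and pass to subsequences freely. The symbols $\lesssim$, $\asymp$, $O$, $o$ refer to the sequence. A statement proved along all sequences holds uniformly once the parameters are close enough to the limit.

Fix a critical point $u_\infty\ge0$, and parameters $(a_i,\mu_i)_{i=1}^\ell$ with $H_i\to0$ and $\Lambda_{ij}\to0$. Let $\cI=\{1,\dots,\ell\}$, with the index $0$ added if $u_\infty>0$. Put $B_i=B(a_i,d_i/2)$ for $i\ge1$, and $B_0=\Omega$, $U_0=u_\infty$, $\mu_0=1$. Let $G$ denote both the Dirichlet Green function and the Green operator of $-\Delta$. For $A\subset\cI$ define
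\[
\sigma_i=G(U_i^p1_{B_i}),\qquad \sigma_A=\sum_{i\in A}\sigma_i,\qquad \cU_A=\sum_{i\in A}U_i^{p-1}.
\]
For a positive superharmonic function $w$ on $\Omega$, write $w_i=\int_{B_i}U_i^pw$.

\subsection{Potential estimates}

We use the two-sided bound and the $3G$ inequality \cite{Z,CZ}:
\begin{gather}
G(x,y)\asymp|x-y|^{2-n}\min\{1,\,d(x)d(y)|x-y|^{-2}\},\label{green}\\
G(x,t)G(t,y)\lesssim G(x,y)\big(|x-t|^{2-n}+|y-t|^{2-n}\big).\notag
\end{gather}
Every positive superharmonic $w$ is an increasing limit of potentials. Hence
\begin{equation}\label{kato}
G(|V|w)\lesssim\|V\|_K\,w,\qquad \|V\|_K:=\sup_x\int_\Omega|x-t|^{2-n}|V(t)|\,dt .
\end{equation}

We have $\sigma_0=u_\infty\asymp d$. For $i\ge1$, the mean value property gives $\sigma_i=(\int_{B_i}U_i^p)\,G(\cdot,a_i)$ outside $B_i$, while $U_i-\sigma_i$ is harmonic in $B_i$. With $\rho_i=\mu_i+|x-a_i|$, the maximum principle and \eqref{green} give
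\begin{equation}\label{sig}
\sigma_i\asymp\mu_i^\gamma\rho_i^{2-n}\min\{1,\,d(x)d_i\rho_i^{-2}\},\qquad 0\le U_i-\sigma_i\lesssim\mu_i^\gamma d_i^{2-n}.
\end{equation}
In particular $\mu_i^\gamma G(x,t)\gtrsim\sigma_i(x)$ for $t\in B(a_i,\mu_i)$. Integrating the $3G$ inequality over this ball yields $G(x,y)\gtrsim\sigma_i(x)\sigma_i(y)$. For $i=0$ this bound follows from \eqref{green}. Therefore
\begin{equation}\label{lower}
w_i\sigma_i\lesssim w\qquad(i\in\cI).
\end{equation}

Call a sequence of functions $e$ \emph{$A$-negligible} if it is uniformly bounded and $\int_\Omega|e|U_i^{p+1}\to0$ for all $i\in A$. Scaling and dominated convergence give $\|\cU_A\|_K\lesssim1$ and $\|e\,\cU_A\|_K\to0$. By \eqref{kato}, and by integration against $-\Delta\sigma_j$, we get for all $j\in\cI$
\begin{equation}\label{small}
G(\cU_Aw)\lesssim w,\qquad G(|e|\cU_Aw)=o(1)w,\qquad \int_\Omega|e|\cU_A\sigma_jw=o(w_j).
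\end{equation}
Call $V$ \emph{$A$-admissible} if $V=(p+e)\cU_A$ with $e$ $A$-negligible. In $U_i^{p+1}dx$-measure we have $\sigma_i/U_i\to1$ and $U_j/U_i\to0$ for $j\ne i$. Thus $p\sigma_A^{p-1}$ and $\sum_{i\in A}pU_i^{p-1}1_{B_i}$ are $A$-admissible.

\subsection{The linear problem}

The functions $Z_0=y\cdot\nabla U+\gamma U$ and $Z_j=\pa_jU$, $1\le j\le n$, span the finite-energy kernel of $\Delta+pU^{p-1}$ \cite{BE}. Fix a radial $\chi\in C_c^\infty(B(0,1))$ with $0\le\chi\not\equiv0$, and set
\[
\psi=(\chi Z_0,\dots,\chi Z_n),\qquad \psi_i(x)=\mu_i^{-\gamma-2}\psi\big((x-a_i)/\mu_i\big)\quad(i\ge1).
\]
Let $\psi_0=u_\infty^{p-1}(\phi_1,\dots,\phi_L)$, where the $\phi_l$ form a basis of the kernel of $\Delta+pu_\infty^{p-1}$ in $H_0^1$. In all cases $|\psi_i|\lesssim\sigma_i^p1_{B_i}$.

\begin{lem}\label{linear}
Let $V$ be $A$-admissible. Far enough along the sequence, for all $F\in L^{2n/(n+2)}$ and all vectors $b_i$, the problem
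\[
-\Delta h-Vh=F+\sum_{i\in A}\bc_i\cdot\psi_i,\qquad \int\psi_ih=b_i\quad(i\in A),\qquad h\in H_0^1(\Omega),
\]
has a unique solution $(h,\bc)$. If $w$ is positive and superharmonic, $G|F|\le w$ and $|b_i|\le w_i$, then $|h|\le Cw$ and $|\bc_i|\le Cw_i$. The constant does not depend on $F$, $b$ or $w$.
\end{lem}

\begin{proof}
It suffices to prove the estimate for bounded $F$. The Fredholm alternative and truncation of $F$ then give the rest. For bounded $F$, each solution lies in $C^1(\overline\Omega)$, so $h/w$ is bounded. If the estimate fails, we can arrange
\[
\sup|h|/w+\sum_i|\bc_i|/w_i=1,\qquad G|F|=o(1)w,\qquad |b_i|=o(w_i).
\]
Put $V_i=pU_i^{p-1}1_{B_i}$ and $q_i=V_ih+\bc_i\cdot\psi_i$. By \eqref{lower} and \eqref{small},
\[
h=\sum_iGq_i+o(1)w,\qquad |q_i|\lesssim V_iw .
\]
Let $m_i=\int_{B_i}U_i^p|h|+|\bc_i|\lesssim w_i$. If $m_j=o(w_j)$, then $1_{B_j}|h|/w$ is $\{j\}$-negligible by \eqref{lower}, and so $G|q_j|=o(1)w$. By the normalization this cannot hold for every $j$. Among the indices with $m_i\asymp w_i$, choose $i$ with $w_i$ largest.

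Let $j\ne i$ be another such index. For fixed $\eta>0$, the indicator of $\{\sigma_i>\eta U_j\}$ is $\{j\}$-negligible. Splitting the integral along this set, we obtain
\[
\int_{B_i}U_i^p\,G|q_j|\lesssim\int V_j\sigma_iw\le p\eta w_j+o(w_i).
\]
Since $w_j\le w_i$ and $\eta$ is arbitrary, $h-Gq_i=o(w_i)$ in $L^1(B_i,U_i^pdx)$.

Suppose $i\ge1$. Rescale so that $U_i=U$, and divide by $w_i$. The functions $Gq_i$ are precompact in $L^1_{\rm loc}$. By the last estimate in \eqref{small}, the functions $U^pw1_{B_i}$ are uniformly integrable and tight. Hence $(h1_{B_i},\bc_i)$ converges in $L^1(U^pdy)\times\R^{n+1}$ to a nonzero pair $(h_*,\bc_*)$ with
\[
h_*=(-\Delta)^{-1}\big(pU^{p-1}h_*+\bc_*\cdot\psi\big),\qquad \int\psi h_*=0 .
\]
Under stereographic projection, $h_*/U$ is an $L^1$ solution of a smooth elliptic equation on $S^n$. So $h_*$ has finite energy. Testing with the $Z_j$ gives $\bc_*=0$, and then the constraints give $h_*=0$. This is a contradiction. For $i=0$ the same argument applies on $\Omega$ without rescaling, with the $\phi_l$ in place of the $Z_j$.
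\end{proof}

\subsection{The surfaces}

Let $z_0=z\in\R^L$ tend to zero, and put $z_i=0$ for $i\ge1$. For $A\subset\cI$ consider
\begin{equation}\label{proj}
-\Delta v=v^p+g,\qquad g=\sum_{i\in A}\bc_i\cdot\psi_i,\qquad \int\psi_i(v-U_i)=z_i\quad(i\in A),\qquad v\in H_0^1(\Omega).
\end{equation}

\begin{prop}\label{surface}
For a small fixed $\eta>0$, problem \eqref{proj} has a unique solution $(v_A,\bc^A)$ with $|v_A-\sigma_A|\le\eta\sigma_A$. It depends smoothly on the parameters. Moreover $v_A/\sigma_A\to1$ uniformly, $\|v_A-\sigma_A\|\to0$ and $\bc^A\to0$.
\end{prop}

\begin{proof}
Write $\sigma=\sigma_A$ and $v=\sigma+h$. Apply Lemma~\ref{linear} with $V=p\sigma^{p-1}$ and with $w$ a multiple of $\sigma$, noting that $\int_{B_i}U_i^p\sigma\asymp1$. We have $\sigma^p+\Delta\sigma=e\,\cU_A\sigma$ with $e$ negligible, and $\int\psi_i(U_i-\sigma)\to0$. For $|h|,|h'|\le\eta\sigma$, the function $N(h)=(\sigma+h)^p-\sigma^p-p\sigma^{p-1}h$ satisfies
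\[
|N(h)-N(h')|\le C\eta\,\cU_A|h-h'| .
\]
By \eqref{small}, the contraction principle applies in the norm $\sup|h|/\sigma$. It gives $h=o(1)\sigma$ and $\bc\to0$, and the equation then gives $\|h\|\to0$. The potential $pv_A^{p-1}$ is admissible, so smooth dependence follows from the implicit function theorem in $W^{2,q}$, $q>n$.
\end{proof}

We set $v_\emptyset=0$. The interactions are measured by
\[
Q_{ij}=\int_\Omega\nabla\sigma_i\cdot\nabla\sigma_j=\int_{B_i}U_i^p\sigma_j,\qquad
\va_i^A=H_i+\sum_{j\in A\setminus\{i\}}Q_{ij}\quad(i\ge1),\qquad
\va^A=\sum_{i\in A\setminus\{0\}}\va_i^A .
\]
Since $\sigma_j$ is superharmonic and $U_i$ is radial, for $i\ge1$ we have
\begin{equation}\label{Q}
\mu_i^\gamma\inf_{B(a_i,\mu_i)}\sigma_j\lesssim Q_{ij}\lesssim\mu_i^\gamma\sigma_j(a_i).
\end{equation}
Together with \eqref{sig}, this gives $Q_{i0}\asymp d_i\mu_i^\gamma$ and $Q_{ij}\lesssim\Lambda_{ij}\lesssim Q_{ij}+H_i+H_j$ for distinct $i,j\ge1$. In particular $\va^\cI\asymp\cE$ if $u_\infty>0$.

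\section{Selection of parameters and energy identities}\label{s3}

\begin{lem}\label{select}
Let $u\ge0$ satisfy \eqref{struwe}, and write $\Gamma=\Gamma(u)$. After changing each $a_i$ and $\mu_i$ by $o(\mu_i)$ and choosing $z\to0$, we have
\[
\|u-v_\cI\|+|\bc^\cI|\lesssim\Gamma,\qquad |I(u)-I(v_\cI)|\lesssim\Gamma^2 .
\]
\end{lem}

\begin{proof}
Rescaled around the $i$th bubble, $u$ converges weakly to $U$. The matrix $\int\chi Z_jZ_k$ is invertible. By the inverse function theorem we can therefore adjust $(a_i,\mu_i)$ so that $\int\psi_i(u-U_i)=0$. Put $z=\int\psi_0(u-u_\infty)$ and $v=v_\cI$. Then $\|u-v\|\to0$.

The function $h=u-v-GI'(u)$ solves $-\Delta h-pv^{p-1}h=F-g$, where
\[
F=u^p-v^p-pv^{p-1}h,\qquad \|F\|_{L^{2n/(n+2)}}\le o(\|u-v\|)+C\Gamma,\qquad \int\psi_ih=O(\Gamma).
\]
Lemma~\ref{linear} with $w=G|F|+C\Gamma\sigma_\cI$ gives $\|h\|_{L^{p+1}}+|\bc^\cI|\le o(\|u-v\|)+C\Gamma$. The equation gives the same bound for $\|h\|$, which proves the first estimate. The second follows from Taylor's formula, since $I'(v)=g$.
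\end{proof}

\subsection{Splitting a configuration}

\begin{lem}\label{split}
Let $A$ be the disjoint union of $A'$ and $A''$, and let $Q=\sum_{i\in A',\,j\in A''}Q_{ij}$. Then
\begin{gather*}
|v_A-v_{A'}|\lesssim\sigma_{A''},\qquad |\bc_i^A-\bc_i^{A'}|\lesssim Q\quad(i\in A'),\\
I(v_A)=I(v_{A'})+I(v_{A''})-(1+o(1))Q .
\end{gather*}
\end{lem}

\begin{proof}
We drop the subscript $A$ and mark the objects attached to $A'$ and $A''$ by primes. On $\{\sigma''\le\sigma'\}$ write $v^p-v'^p=V(v-v')$, and put $V=0$ elsewhere. Then $V$ is $A'$-admissible, and
\[
(-\Delta-V)(v-v')=F+\sum_{i\in A'}(\bc_i-\bc_i')\cdot\psi_i,\qquad |F|\lesssim\cU_{A''}\sigma'' .
\]
Also $\int\psi_i(v-v')=0$ for $i\in A'$. Lemma~\ref{linear} with $w=C\sigma''$ gives the first two claims. They also hold with $A'$ and $A''$ exchanged.

Let $\underline\sigma=\min(\sigma',\sigma'')$ and $k=v-v'-v''$. The first claim gives
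\[
|k|\lesssim\underline\sigma,\qquad |v^p-v'^p-v''^p|\lesssim\cU\underline\sigma .
\]
The ratio $e=\underline\sigma/\max(\sigma',\sigma'')$ is $A$-negligible. So \eqref{small} gives $\int\cU\underline\sigma^2=\int e\,\cU\sigma'\sigma''=o(Q)$. Moreover $\int|\psi_i|\underline\sigma\lesssim Q$ for $i\in A$. Testing the equation for $k$ with $k$, we get $\|k\|^2=o(Q)$. Taylor's formula at $v$ then gives $I(v'+v'')=I(v)+o(Q)$.

Finally,
\[
\big|(v'+v'')^{p+1}-v'^{p+1}-v''^{p+1}-(p+1)(v'^pv''+v'v''^p)\big|\lesssim e^{\min(1,p-1)}\,\cU\sigma'\sigma'',
\]
and the right side has integral $o(Q)$. Both $v'^p$ and $-\Delta v'$ differ from $-\Delta\sigma'$ by an $A'$-negligible multiple of $\cU_{A'}\sigma'$, and likewise for $v''$. Hence each of $\int v'^pv''$, $\int v'v''^p$ and $\int\nabla v'\cdot\nabla v''$ equals $(1+o(1))Q$. The energy formula follows.
\end{proof}

\begin{lem}\label{single}
For $i\ge1$ we have $|\bc^{\{i\}}|+|I(v_{\{i\}})-E_0|\lesssim H_i$. If $u_\infty>0$, there is $\gamma_0\in(0,1]$ such that $|I(v_{\{0\}})-I(u_\infty)|\lesssim|\bc^{\{0\}}|^{1+\gamma_0}$.
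\end{lem}

\begin{proof}
Let $v=v_{\{i\}}$, and let $w$ be the constant $\mu_i^\gamma d_i^{2-n}$, so that $w_i\asymp H_i$. By \eqref{sig}, $|\sigma_i^p+\Delta\sigma_i|\lesssim U_i^{p-1}w$. Apply Lemma~\ref{linear} to $v-\sigma_i$, with $V$ the difference quotient of $t^p$ between $\sigma_i$ and $v$. This gives $|v-U_i|\lesssim w$ and $|\bc|\lesssim H_i$. Now use the identity $I(v)=\frac1n\int v^{p+1}+\frac12\int gv$.

Since $u_\infty\asymp d$, the map $v\mapsto v^p$ is analytic near $u_\infty$ from $W^{2,q}\cap H_0^1$ to $L^\infty$; this observation goes back to \cite{FS}. So $z\mapsto I(v_{\{0\}})$ is analytic. By \eqref{proj}, its gradient is $\bc^{\{0\}}$. The second claim is therefore {\L}ojasiewicz's inequality.
\end{proof}

In the setting of Lemma~\ref{select}, with $E=I(u_\infty)+\ell E_0$, repeated splitting gives
\begin{equation}\label{energy}
I(u)-E=-(1+o(1))\sum_{\substack{i,j\in\cI\\ i<j}}Q_{ij}+O\Big(\Gamma^2+\sum_iH_i\Big)+O\big((\Gamma+\va^\cI)^{1+\gamma_0}\big).
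\end{equation}
The last term is absent when $u_\infty=0$.

\subsection{Pohozaev identities}

Fix $i\in A\setminus\{0\}$ and a ball $B\subset\Omega$ centered at $a_i$. Put
\[
X_0=x-a_i,\quad \mathcal L_0=X_0\cdot\nabla+\gamma,\qquad X_j=e_j,\quad \mathcal L_j=\pa_j\quad(1\le j\le n).
\]
For $v=v_A$, integration by parts gives
\begin{equation}\label{poh}
P_{ij}(v):=\int_{\pa B}\Big[\Big(\frac{|\nabla v|^2}2-\frac{v^{p+1}}{p+1}\Big)X_j\cdot\nu-\pa_\nu v\,\mathcal L_jv\Big]=\int_Bg\,\mathcal L_jv .
\end{equation}
For a function $\kappa|x-a_i|^{2-n}+R$ with $R$ harmonic in $B$, the quadratic part of the boundary integral equals
\begin{equation}\label{mass}
(n-2)|S^{n-1}|\,\kappa\,(\mathcal L_jR)(a_i).
\end{equation}
Suppose that $B$ contains the support of $\psi_i$ and meets no other support. The numbers $\int\psi_iU_i$ do not depend on $(a_i,\mu_i)$. Differentiating the constraints in \eqref{proj} and using $I'(v)=g$, we obtain
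\begin{equation}\label{grad}
\mu_i\pa_{\mu_i}I(v)=-P_{i0}(v),\qquad \pa_{a_i^j}I(v)=-P_{ij}(v).
\end{equation}

\section{Projection estimates}\label{s4}

This section describes the configurations in which every bubble interacts much more strongly than the multipliers. Reading off a vanishing regular part from a Pohozaev identity is the classical device of blow-up analysis; see \cite{Li,DHR}.

\begin{prop}\label{structure}
Write $v=v_A$, $\bc=\bc^A$ and $\va_i=\va_i^A$. Suppose that $|\bc|=o(\va_i)$ for every $i\in A\setminus\{0\}$. Then the following hold for all such $i$.
\begin{itemize}
\item[(i)] $\va_i\asymp H_i$, and $|a_i-a_j|\gtrsim d_i$ for all $j\in A\setminus\{0,i\}$. If $0\in A$, then $d_i\to0$.
\item[(ii)] If $d_i\to0$, then $\va_i\lesssim|\bc|^\theta$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step 1. Proof of (i).} We order the bubbles by increasing $\mu_i$ and argue by induction. Define $r$ by $(\mu_i/r)^{n-2}=\va_i$, so that $\mu_i\ll r\le d_i$. We claim that
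\begin{equation}\label{far}
\mu_j+|a_j-a_i|\gtrsim r\qquad(j\in A\setminus\{0,i\}).
\end{equation}
For an earlier $j$, the induction hypothesis gives $|a_j-a_i|\gtrsim d_j$, and hence $|a_j-a_i|\gtrsim d_i$. For a later $j$, failure of \eqref{far} would give, by \eqref{sig} and \eqref{Q},
\[
Q_{ij}\gtrsim(\mu_i\mu_j)^\gamma(\mu_j+|a_j-a_i|)^{2-n}\gg\va_i,
\]
which is impossible.

Let a hat denote the rescaling $\hat v(y)=r^{n-2}\mu_i^{-\gamma}v(a_i+ry)$. By \eqref{sig}, \eqref{Q} and \eqref{far}, there is a small $c_1>0$ such that
\[
\hat\sigma_j\asymp Q_{ij}/\va_i\le1\quad(j\ne i),\qquad |\hat\sigma_i-\hat U_i|\lesssim H_i/\va_i\le1\qquad\text{on }|y|\le2c_1 .
\]
Since $|g|\lesssim v^p$, we have $|\Delta\hat v|\lesssim(\mu_i/r)^2\hat v^p$. Thus $\hat v\to c_0|y|^{2-n}+R$ in $C^1_{\rm loc}(\{0<|y|<2c_1\})$, where $R$ is bounded and harmonic.

Apply \eqref{poh} on $B=B(a_i,c_1r)$. If the support of $\psi_j$, $j\ne i$, meets $B$, then $r\lesssim\mu_j$ by \eqref{far}, provided $c_1$ is small. So $|X_0|\lesssim\mu_j$ on $B\cap\operatorname{supp}\psi_j$ for every $j\in A$. As $\|\psi_j\|_{L^2}\lesssim\mu_j^{-1}$ and $\|v\|\lesssim1$, we get $|P_{i0}(v)|\lesssim|\bc|=o(\va_i)$. On the other hand, \eqref{mass} gives
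\[
P_{i0}(v)=\va_i\big(C_nR(0)+o(1)\big),\qquad C_n>0 .
\]
Hence $R(0)=0$. If $H_i=o(\va_i)$, the bounds on the $\hat\sigma_j$ would give $R(0)>0$. Therefore $\va_i\asymp H_i$, that is, $r\asymp d_i$. Since $\mu_j\ll d_j\le d_i+|a_i-a_j|$, \eqref{far} now gives $|a_i-a_j|\gtrsim d_i$. This completes the induction.

If $0\in A$, then $d_i\mu_i^\gamma\asymp Q_{i0}\lesssim H_i$. So $d_i^{n-1}\lesssim\mu_i^\gamma\to0$.

\medskip
\textbf{Step 2. Proof of (ii).} Among the bubbles with $d_i\to0$, choose one with $H_i$ largest. By (i), it suffices to treat this bubble. Let $\bar a$ be the boundary point nearest to $a_i$, with inner normal $e_n$. Rescale by
\[
\hat v(y)=d_i^{n-2}\mu_i^{-\gamma}v(\bar a+d_iy).
\]
The domains and their Green functions converge to those of $\{y_n>0\}$. We divide the indices $j\in A$ into three classes.

(a) $|a_j-\bar a|\lesssim d_i\asymp d_j$. By (i), the rescaled centers converge to distinct points $y_j$. For $j\ne i$ we have $(H_iH_j)^{1/2}\asymp Q_{ij}\lesssim\min(H_i,H_j)$, so $\mu_j\asymp\mu_i$. Thus, away from $y_j$,
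\[
\hat\sigma_j\to\kappa_j\big(|y-y_j|^{2-n}-|y-\bar y_j|^{2-n}\big),\qquad\kappa_j>0,
\]
where $\bar y_j$ is the reflection of $y_j$ in $\{y_n=0\}$.

(b) $|a_j-\bar a|\lesssim d_i$ and $d_j\ll d_i$. By \eqref{sig} and the choice of $i$, on compact subsets of the half-space
\[
\hat\sigma_j\lesssim(H_j/H_i)^{1/2}(d_j/d_i)^{n/2}\to0 .
\]

(c) $j=0$ or $|a_j-\bar a|\gg d_i$. By \eqref{sig} and \eqref{Q}, locally $\hat\sigma_j\lesssim(Q_{ij}/H_i)(y_n+o(1))$. Also $|\Delta\hat\sigma_j|=o(\hat\sigma_j)$ locally. The limit is a nonnegative harmonic function bounded by $Cy_n$, hence a nonnegative multiple of $y_n$.

As in Step 1, $\hat v$ converges in $C^1$ away from the $y_j$. Its limit is the sum of the functions in (a) and a term $by_n$ with $b\ge0$. Let $R_j$ be the regular part of the limit at $y_j$. The forces between distinct poles cancel in pairs, so with $j,k$ ranging over class (a),
\[
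\sum_j\kappa_j\pa_nR_j(y_j)=b\sum_j\kappa_j+(n-2)\sum_{j,k}\kappa_j\kappa_k\frac{(y_j+y_k)\cdot e_n}{|y_j-\bar y_k|^n}>0 .
\]
Apply \eqref{poh} on the balls $B(a_j,c_1d_i)$ with $c_1$ small. By (i), such a ball meets only the supports of $\psi_j$ and $\psi_0$. Using \eqref{mass}, we find
\[
H_i/d_i\lesssim\sum_jP_{jn}(v)\lesssim|\bc|/\mu_i .
\]
Since $\mu_i/d_i=H_i^{1/(n-2)}$, this says $H_i\lesssim|\bc|^\theta$.
\end{proof}

\section{The gradient inequality for separated interior bubbles}\label{s5}

In this section $S\subset\{1,\dots,\ell\}$ is nonempty. For $i\in S$, the centers $a_i$ converge to distinct points $a_i^0\in\Omega$, and the scales $\mu_i$ are mutually comparable. Put $f=I(v_S)-|S|E_0$.

\begin{prop}\label{interior}
We have $|f|\lesssim\sum_{i\in S}\big(|\mu_i\pa_{\mu_i}f|+|\nabla_{a_i}f|\big)$.
\end{prop}

\subsection{Dulac expansions}

For $M\ge1$ let
\[
D_M=\{T\in\C:\ \re T>M(1+|\im T|^{1/2})\}.
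\]
On $D_M$, every power of $T$ is $O(e^{\epsilon\re T})$ for each $\epsilon>0$. The next lemma is the form of the Phragm\'en--Lindel\"of principle used in \cite{Il}.

\begin{lem}\label{PL}
Let $J>0$. Let $F$ be bounded and holomorphic on $D_M$, with values in a Banach space, and $O(e^{-JT})$ on the real axis. Then
\[
|F(T)|\le(\sup|F|)\exp\big(-J\re(T-3M\sqrt T)\big).
\]
In particular $|F|\le(\sup|F|)e^{-J\re T/2}$ on $D_{M'}$, where $M'$ depends only on $M$. If the hypothesis holds for all $J$, then $F=0$.
\end{lem}

\begin{proof}
On $\pa D_M$ we have $\re(T-3M\sqrt T)\le0$. The function $Fe^{J(T-3M\sqrt T)}$ has exponential type, and it is bounded on $\pa D_M$ and on the real axis. Each half of $D_M$ lies in a quadrant, so the function is bounded by the Phragm\'en--Lindel\"of principle. Its modulus is then at most $\sup|F|$ by the maximum principle.
\end{proof}

Let $\mathcal O$ be an open subset of a complex Banach space. We say that a bounded holomorphic map $F$ on $D_M\times\mathcal O$ has a \emph{Dulac expansion} if, for every $J$,
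\[
F(T,\xi)=F^J(e^{-T},Te^{-T},\xi)+O(e^{-J\re T})\qquad\text{uniformly on }D_M\times\mathcal O,
\]
where $F^J$ is a polynomial in its first two arguments with bounded holomorphic coefficients. Its \emph{leading term} is $F^J(0,0,\xi)$, $J\ge1$. By Taylor's formula, composition with a holomorphic map preserves this property locally.

\begin{lem}\label{closed}
Let $F_m$ be uniformly bounded holomorphic maps on $D_M\times\mathcal O$, each a polynomial in $(e^{-T},Te^{-T})$ for fixed $\xi$. If $F_m\to F$ pointwise, then $F$ has a Dulac expansion on some $D_{M'}\times\mathcal O$.
\end{lem}

\begin{proof}
The limit $F$ is holomorphic by Vitali's theorem. Let $\mathcal D_J=\prod_{j=0}^{J-1}(\pa_T+j)^{j+1}$. This operator annihilates $T^be^{-jT}$ for $b\le j<J$. Thus each $\mathcal D_JF_m$ is $O(e^{-(J-1/2)T})$ on the real axis. By Cauchy's estimates, these maps are bounded on $D_{2M}$ uniformly in $m$ and $\xi$. Lemma~\ref{PL} makes the decay uniform, and in the limit
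\[
|\mathcal D_JF|\le C_Je^{-(J-2/3)T}\qquad\text{for real }T .
\]
Invert each factor of $\mathcal D_J$ by integrating from $+\infty$. We find that, for real $T$, $F$ differs by $O(e^{-(J-2/3)T})$ from an element $\sum_{b\le j<J}F_{jb}(\xi)T^be^{-jT}$ of the kernel, with bounded holomorphic coefficients. The difference is bounded on $D_M\times\mathcal O$. By Lemma~\ref{PL} it is $O(e^{-(J-2/3)\re T/2})$ on $D_{M'}\times\mathcal O$, and $J$ is arbitrary.
\end{proof}

\subsection{Continuation of the reduced energy}

We will fix a large number $R$ and a small number $\varrho$. Write
\[
\mu_i=r_ie^{-T}/R,\qquad \zeta=(a_i-a_i^0,\ r_i-r_i^0)_{i\in S}\in\R^N,
\]
where $r_i^0=\varrho\lim\mu_i/\mu_{i_0}$ for a fixed $i_0\in S$. This parametrization is redundant, which does no harm. Our sequence corresponds to $T\to+\infty$ and $\zeta\to0$.

\begin{prop}\label{dulac}
The function $f(T,\zeta)$ extends holomorphically to a set $D_M\times\{\zeta\in\C^N:|\zeta|<\delta\}$. The extension has a Dulac expansion with leading term zero.
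\end{prop}

\begin{proof}
We divide $\Omega$ into the cores $|x-a_i|<R\mu_i$, the necks $R\mu_i<|x-a_i|<r_i$, and the exterior region. Fix $s>n+2$ and write $H^s=H^s(S^{n-1};\C)$, which is an algebra.

\medskip
\textbf{Step 1. The neck.} Put
\[
v=c_0\mu_i^\gamma|x-a_i|^{2-n}W,\qquad t=\log\frac{|x-a_i|}{R\mu_i}\in[0,T].
\]
Let $\sL$ act as multiplication by $l$ on spherical harmonics of degree $l$, and let $\sL'=\sL+n-2$. The equation $-\Delta v=v^p$ becomes
\[
(\pa_t+\sL)(\pa_t-\sL')W=-\eta e^{-2t}W^p,\qquad \eta=n(n-2)R^{-2}.
\]
We solve it in the form
\begin{equation}\label{neck}
\begin{aligned}
W(t)={}&e^{-t\sL}\alpha+e^{-(T-t)\sL'}\beta\\
&+\frac{\eta}{\sL+\sL'}\Big[\int_0^te^{-(t-\tau)\sL}e^{-2\tau}W^p\,d\tau+\int_t^Te^{-(\tau-t)\sL'}e^{-2\tau}W^p\,d\tau\Big].
\end{aligned}
\end{equation}
For $T\in D_1$, we let $t$ and $\tau$ run along the polygonal path from $0$ through $\re T$ to $T$. The real part is nondecreasing along this path, so all the operator exponentials in \eqref{neck} are contractions of $H^s$. Moreover
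\[
\int|e^{-2\tau}|\,|d\tau|\le\tfrac12+|\im T|e^{-2\re T}\le1 .
\]
Choose $\delta_1$ so that the binomial series for $W^p$ converges normally on $\|W-1\|_{H^s}\le4\delta_1$. Let $\|\alpha-1\|_{H^s},\|\beta\|_{H^s}<\delta_1$. For $R$ large, the right side of \eqref{neck} is a contraction on the continuous $H^s$-valued functions on the path with $\|W-1\|_{H^s}\le3\delta_1$, uniformly in $T$. Differentiating \eqref{neck} in $t$ gives a formula for $W'$, which is bounded in $H^{s-1}$.

We claim that the Cauchy data
\begin{equation}\label{data}
\big(W(0),W'(0),W(T),W'(T)\big)\in(H^s\times H^{s-1})^2
\end{equation}
have a Dulac expansion, with parameters $(\alpha,\beta)$.

In the right side of \eqref{neck}, replace $W^p$ by its Taylor polynomial of degree $m$ at $1$, and project onto harmonics of degree at most $m$. Let $W_m$ be the $m$th iterate of this map, starting from $1$. These maps are uniform contractions and converge pointwise to the original map. Hence the Cauchy data of $W_m$ are uniformly bounded and converge pointwise to \eqref{data}.

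Consider finite sums of terms
\begin{equation}\label{terms}
t^aT^be^{-jt}e^{-k(T-t)}\,Y,\qquad a,b,j,k\in\mathbb Z_{\ge0},\quad a+b\le j,\quad b\le k,
\end{equation}
with $Y$ a spherical harmonic. They form an algebra, which is stable under $\pa_t$ and contains the projections of $e^{-t\sL}\alpha$ and $e^{-(T-t)\sL'}\beta$. Insert a term \eqref{terms}, with $Y$ of degree $l$, in place of $W^p$ in the integrals of \eqref{neck}.
\begin{itemize}
\item The endpoint $\tau=t$ produces terms with exponents $(j+2,k)$, the same $b$, and degree at most $a+1$ in $t$.
\item The endpoint $\tau=0$ produces a multiple of $T^be^{-(l+k)t}e^{-k(T-t)}Y$.
\item The endpoint $\tau=T$ produces terms $T^{b'}e^{-(j+2)t}e^{-(j+l+n)(T-t)}Y$ with $b'\le a+b+1$.
\end{itemize}
All of these have the form \eqref{terms}. So $W_m$ and $W_m'$ are sums of such terms. At $t=0$ and at $t=T$, each term \eqref{terms} is a polynomial in $(e^{-T},Te^{-T})$. The claim now follows from Lemma~\ref{closed}.

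Let $W_\alpha$ solve \eqref{neck} on $[0,\infty)$ with $T=\infty$ and $\beta=0$. It tends to a constant $W_\alpha(\infty)$. As $T\to+\infty$ along the real axis, the contraction estimate gives
\begin{equation}\label{necklimit}
W-W_\alpha-e^{-(T-t)\sL'}\beta\to0\qquad\text{uniformly on }[0,T].
\end{equation}
So the leading term of \eqref{data} is $(W_\alpha(0),W_\alpha'(0),W_\alpha(\infty)+\beta,\sL'\beta)$. The bubble itself corresponds to $W_{\alpha^0}=(1+R^{-2}e^{-2t})^{-\gamma}$, with a constant $\alpha^0=1+O(R^{-2})$. We fix $R$ so large that also $\|\alpha^0-1\|_{H^s}<\delta_1$.

\medskip
\textbf{Step 2. The exterior.} Put $v=e^{-\gamma T}\phi$. Then
\[
-\Delta\phi=e^{-2T}\phi^p\quad\text{in }\Omega\setminus\bigcup_i\overline{B(a_i,r_i)},\qquad \phi=0\quad\text{on }\pa\Omega .
\]
Near the $i$th sphere, $\phi=c_0(r_i/R)^\gamma|x-a_i|^{2-n}W_i$. The limit profile is
\[
\phi^0=\Big(\int_{\R^n}U^p\Big)\sum_i(r_i^0/R)^\gamma G(\cdot,a_i^0).
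\]
On the $i$th sphere it corresponds to $W_i=1+\beta_i^0$ with $\|\beta_i^0\|_{H^s}=O(\varrho^{n-2})$. Fix $\varrho$ so small that the balls are disjoint and contained in $\Omega$, and $\|\beta_i^0\|_{H^s}<\delta_1$.

Pull the problem back to the domain with $\zeta=0$. We use diffeomorphisms that are affine in $\zeta$, are similarities near the spheres, and equal the identity near $\pa\Omega$. The coefficients are then holomorphic in $\zeta$. Since $\phi^0\asymp d$, the map $\phi\mapsto\phi^p$ is holomorphic near $\phi^0$ on the functions in $W^{2,q}$ that vanish on $\pa\Omega$. By the implicit function theorem, the Dirichlet problem has a solution that is holomorphic in $e^{-2T}$, in $\zeta$, and in the boundary values $\omega_i\in H^s$ of $W_i$, near $(0,0,(1+\beta_i^0)_i)$. Let $\mathcal N_i(e^{-2T},\zeta,\omega)$ be the resulting value of $|x-a_i|\,\pa_{|x-a_i|}W_i$ on the $i$th sphere. By elliptic regularity it is locally bounded in $H^{s-1}$, and hence holomorphic with values in $H^{s-1}$.

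\medskip
\textbf{Step 3. Matching.} In the $i$th core put $V_i(y)=\mu_i^\gamma v(a_i+\mu_iy)$ and $\widetilde V_i=c_0^{-1}|y|^{n-2}V_i$. The unknown is $\Xi=(V_i,\bc_i,\alpha_i,\beta_i)_{i\in S}$, with $V_i\in H^{s+1/2}(B(0,R))$. Let $W_i$ solve \eqref{neck} with data $(\alpha_i,\beta_i)$. We impose
\begin{gather}
-\Delta V_i=V_i^p+\bc_i\cdot\psi\quad\text{in }B(0,R),\qquad \int\psi(V_i-U)=0,\label{m1}\\
\big(\widetilde V_i,\,|y|\pa_{|y|}\widetilde V_i\big)\big|_{|y|=R}=\big(W_i(0),W_i'(0)\big),\label{m2}\\
W_i'(T)=\mathcal N_i\big(e^{-2T},\zeta,(W_j(T))_{j\in S}\big).\label{m3}
\end{gather}
Write this system as $\mathcal F(T,\zeta,\Xi)=0$. By Steps 1 and 2, $\mathcal F$ has a Dulac expansion for $(\zeta,\Xi)$ near $(0,\Xi^0)$, where $\Xi^0=(U,0,\alpha^0,\beta_i^0)_i$. Its leading term $\mathcal F_0$ vanishes at $(0,\Xi^0)$. In $\mathcal F_0$, the equations \eqref{m1}--\eqref{m2} involve neither $\beta$ nor $\zeta$. So $D_\Xi\mathcal F_0(0,\Xi^0)$ is block triangular. We check that its diagonal blocks are invertible.

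The derivative of $\alpha\mapsto(W_\alpha(0),W_\alpha'(0))$ differs from $\dot\alpha\mapsto(\dot\alpha,-\sL\dot\alpha)$ by a compact operator, since the integral term gains a derivative. Up to compact terms and $n+1$ additional unknowns and equations, the linearization of \eqref{m1}--\eqref{m2} is therefore the transmission problem for $\Delta$ across $|y|=R$ with decay at infinity. That problem is uniquely solvable, so the block is Fredholm of index zero. An element of its kernel gives a function $\dot V=O(|y|^{2-n})$ on $\R^n$ with
\[
-\Delta\dot V=pU^{p-1}\dot V+\dot\bc\cdot\psi,\qquad \int\psi\dot V=0 .
\]
As in Lemma~\ref{linear}, $\dot\bc=0$ and $\dot V=0$. Then $\dot\alpha=0$ by the linearization of \eqref{neck}.

For the other block, consider a function that is continuous on $\overline\Omega$, harmonic off the spheres and zero on $\pa\Omega$. Up to constant factors, the derivative of \eqref{m3} in $\beta$ maps its values on the spheres to the jumps of its normal derivative. This is an isomorphism from $(H^s)^S$ to $(H^{s-1})^S$, whose inverse is the single layer potential of $G$.

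Thus $\Xi\mapsto\Xi-(D_\Xi\mathcal F_0(0,\Xi^0))^{-1}\mathcal F$ is a contraction of a small ball about $\Xi^0$, for $T\in D_M$ and $|\zeta|<\delta$, if $M$ is large and $\delta$ is small. Its fixed point $\Xi(T,\zeta)$ is bounded and holomorphic. The same contraction, on the same ball and with the same $\delta$, solves $\mathcal F^J(t_1,t_2,\zeta,\Xi)=0$ when $(t_1,t_2)$ is small in terms of $J$. That solution $\Xi^J$ is holomorphic in $(t_1,t_2,\zeta)$, and
\[
\Xi(T,\zeta)=\Xi^J(e^{-T},Te^{-T},\zeta)+O(e^{-J\re T})\qquad\text{for large }|T| .
\]
Taylor expansion of $\Xi^J$ shows that $\Xi$ has a Dulac expansion. The leading term of $\bc_i$ is zero for all $\zeta$, by the triangular structure.

\medskip
\textbf{Step 4. The energy.} For real $(T,\zeta)$, the solution $\Xi$ is real by uniqueness. The three pieces fit together to a solution $v$ of \eqref{proj}. As $T\to+\infty$ and $\zeta\to0$, we have $V_i\to U$ uniformly, $\phi\to\phi^0$ in $C^1$, and \eqref{necklimit}. Hence $v/\sigma_S\to1$ uniformly, and $v=v_S$ by Proposition~\ref{surface}. By \eqref{poh} and \eqref{grad},
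\[
\pa_Tf=\sum_{i\in S}\int(\bc_i\cdot\psi)(y\cdot\nabla V_i+\gamma V_i)\,dy .
\]
The right side is a polynomial in $\Xi$, so it has a Dulac expansion, with leading term zero. Also $f\to0$ as $T\to+\infty$. Integrating from $+\infty$ along horizontal rays gives the required extension.
\end{proof}

\subsection{Curve selection}

Let $\cA_N$ be the ring of germs of functions $F$ that are holomorphic on some set $D_M\times\{\zeta\in\C^N:|\zeta|<\delta\}$ and satisfy there, for all $J$,
\[
F=\sum_{j_0\le j\le J}e^{-jT}F_j(T,\zeta)+O(e^{-J\re T}).
\]
Here $j_0\in\mathbb Z$, and each $F_j$ is holomorphic on $\{|T|>M\}\times\{|\zeta|<\delta\}$ and bounded by a constant times a power of $|T|$. This ring is stable under differentiation, and it contains $f$.

If $F\ne0$, then some $F_j$ is nonzero by Lemma~\ref{PL}. Taking the top term of the Laurent series at $T=\infty$ of the first such $F_j$, we get
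\begin{equation}\label{lead}
F=e^{-jT}T^m\widetilde F,\qquad \widetilde F\in\cA_N,\qquad \widetilde F(T,\zeta)\to F_*(\zeta)\not\equiv0\quad\text{as }|T|\to\infty,
\end{equation}
with locally uniform convergence in $\zeta$. Near a compact set on which $F_*$ has no zeros, the geometric series gives an expansion of the same kind for $1/\widetilde F$.

In particular $\cA_0$ is a field. Its elements that are real on the real axis form a Hardy field, that is, a field of germs at $+\infty$ of differentiable real functions which is closed under differentiation. The real closure of a Hardy field is again a Hardy field \cite{Ro}. Adjoining $\sqrt{-1}$, we obtain an algebraically closed field $\mathbb K\supset\cA_0$ of germs of $C^1$ functions at $+\infty$. Its nonzero elements are eventually nonvanishing, and the real and imaginary parts of its elements are eventually monotone.

The next proof follows the classical proof of R\"uckert's Nullstellensatz. Weierstrass preparation is used only in the variables $\zeta$.

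\begin{lem}\label{arc}
Let $\mathcal H\subset\cA_N$ be a finite set containing $F^{(0)},\dots,F^{(k)}$. Suppose that
\begin{equation}\label{system}
F^{(0)}\ne0,\qquad F^{(1)}=\dots=F^{(k)}=0
\end{equation}
holds at a sequence of points $(T_m,\zeta_m)$, with $T_m\to+\infty$ real and $\zeta_m\to0$. Then for every small $\delta>0$ there is $\zeta(\cdot)\in\mathbb K^N$ with the following properties. For all large $T$, $|\zeta(T)|<\delta$ and \eqref{system} holds at $(T,\zeta(T))$. Moreover $F(T,\zeta(T))\in\mathbb K$ for all $F\in\mathcal H$.
\end{lem}

\begin{proof}
We use induction on $N$. The case $N=0$ follows from \eqref{lead}. If $F^{(1)},\dots,F^{(k)}$ all vanish identically, take a small constant $\zeta$ with $F^{(0)}_*(\zeta)\ne0$.

Otherwise assume that $F=F^{(1)}$ is nonzero, and write $\zeta=(\zeta',\zeta_N)$. After a linear change of $\zeta$, we have $F_*(0,\cdot)\not\equiv0$. Choose a small $\delta'<\delta/2$ such that this function has no zeros in $0<|\zeta_N|\le\delta'$. For $|T|$ large and $\zeta'$ small, $F(T,\zeta',\cdot)$ has a constant number of zeros in $|\zeta_N|<\delta'$. Their power sums are
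\[
\frac1{2\pi i}\oint_{|t|=\delta'}t^l\,\frac{\pa_t\widetilde F(T,\zeta',t)}{\widetilde F(T,\zeta',t)}\,dt\in\cA_{N-1}.
\]
So they are the roots of a monic polynomial $P\in\cA_{N-1}[\zeta_N]$, which tends to a power of $\zeta_N$ as $|T|\to\infty$ and $\zeta'\to0$. Each $\Phi\in\mathcal H$ agrees at these roots with the polynomial
\[
R_\Phi=\frac1{2\pi i}\oint_{|t|=\delta'}\frac{\Phi(T,\zeta',t)}{P(t)}\,\frac{P(t)-P(\zeta_N)}{t-\zeta_N}\,dt\in\cA_{N-1}[\zeta_N].
\]
Consider the statement that some $\zeta_N$ satisfies
\[
R_{F^{(0)}}\ne0,\qquad P=R_{F^{(2)}}=\dots=R_{F^{(k)}}=0 .
\]
By quantifier elimination, it is equivalent, over all algebraically closed fields of characteristic zero, to a finite disjunction of systems in the coefficients of these polynomials. Each system consists of polynomial equations and one inequation, with integer coefficients. One of the systems holds along a subsequence of $(T_m,\zeta_m')$.

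Apply the induction hypothesis to that system, including in the finite set all coefficients of $P$ and of the $R_\Phi$. We obtain a small arc $\zeta'(\cdot)\in\mathbb K^{N-1}$ along which these coefficients lie in $\mathbb K$ and satisfy the system. Since $\mathbb K$ is algebraically closed, a suitable $\zeta_N(\cdot)\in\mathbb K$ exists. It is a root of $P$, so $|\zeta_N|<\delta'$. Finally $\Phi=R_\Phi\in\mathbb K$ along the arc.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{interior}]
It suffices to show that $|f|\lesssim|\nabla_{T,\zeta}f|$. If this fails, then along a subsequence $f\ne0$ and $\xi:=\nabla_{T,\zeta}f/f\to0$. Regard $\xi\in\C^{N+1}$ as additional variables, and apply Lemma~\ref{arc} to the system
\[
f\ne0,\qquad \nabla_{T,\zeta}f-\xi f=0,
\]
with $\delta<1/4$. We obtain an arc along which $\varphi(T)=f(T,\zeta(T))$ does not vanish and
\[
|\varphi'|\le\tfrac14\big(1+|d\zeta/dT|\big)|\varphi| .
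\]
The real and imaginary parts of the components of $\zeta(T)$ are bounded and eventually monotone. So $d\zeta/dT$ is integrable, and $|\varphi(T)|\ge ce^{-T/4}$ for some $c>0$. But $f=O(Te^{-T})$ by Proposition~\ref{dulac}, a contradiction.
\end{proof}

\section{Energy-gap consequences}\label{s6}

\subsection{Proof of the inequalities}

Suppose that \eqref{LS} fails. By \eqref{YI}, there is a sequence $u\ge0$ with $I(u)\to E=\frac1nr^{n/2}$ and $\Gamma(u)^\theta=o(|I(u)-E|)$. It is a Palais--Smale sequence, so \eqref{struwe} holds. Likewise, a failure of Theorem~\ref{second} produces a sequence satisfying \eqref{struwe}. It therefore suffices to prove the estimates along a subsequence of any sequence satisfying \eqref{struwe}. Choose the parameters as in Lemma~\ref{select}, which changes $\cE$ by a factor $1+o(1)$. Write $\Gamma=\Gamma(u)$, and note that $\Gamma\to0$.

Start with $A=\cI$. If some $i\in A\setminus\{0\}$ has $\va_i^A\lesssim\Gamma$ along a subsequence, remove it from $A$. By Lemmas~\ref{split} and \ref{single}, this changes the remaining multipliers by $O(\Gamma)$ and lowers the energy by $E_0+O(\Gamma)$. After finitely many steps we reach a set $A$ with
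\begin{equation}\label{reduced}
|\bc^A|\lesssim\Gamma,\qquad \va^\cI\lesssim\va^A+\Gamma,\qquad I(u)=I(v_A)+|\cI\setminus A|E_0+O(\Gamma),
\end{equation}
and with $\Gamma=o(\va_i^A)$ for all $i\in A\setminus\{0\}$. Thus Proposition~\ref{structure} applies. Divide $A\setminus\{0\}$ into the set $S'$ of bubbles with $d_i\to0$ and the set $S$ of bubbles with $d_i\asymp1$. Then
\begin{equation}\label{bdry}
\va':=\sum_{j\in S'}\va_j^A\lesssim\Gamma^\theta .
\end{equation}

\medskip
\textbf{Case 1: $S=\emptyset$.} By Proposition~\ref{structure}(i), this is always the case when $u_\infty>0$. From \eqref{reduced} and \eqref{bdry} we get $\va^\cI\lesssim\Gamma^\theta$. Then \eqref{energy} gives $|I(u)-E|\lesssim\Gamma^\theta$.

If $u_\infty>0$ and all $d_i\ge\delta_0$, then $S'$ is empty as well, so $\cE\asymp\va^\cI\lesssim\Gamma$. In this situation $H_i=o(Q_{i0})$. Hence $\sum_{i<j}Q_{ij}\asymp\cE$, and \eqref{energy} becomes
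\[
I(u)-E=-(1+o(1))\sum_{i<j}Q_{ij}+O(\Gamma^{1+\gamma_0}).
\]
This proves Theorem~\ref{second}.

\medskip
\textbf{Case 2: $S\ne\emptyset$.} Now $u_\infty=0$. By Proposition~\ref{structure}(i), the centers $a_i$, $i\in S$, converge to distinct interior points. For distinct $i,j\in S$ we also have
\[
(\mu_i\mu_j)^\gamma\asymp Q_{ij}\lesssim H_i\asymp\mu_i^{2\gamma}.
\]
So the scales $\mu_i$, $i\in S$, are all comparable to one of them, say $\mu$. We are in the setting of Section~\ref{s5}. By \eqref{reduced} and Lemmas~\ref{split} and \ref{single},
\begin{equation}\label{tof}
I(u)-E=f+O(\Gamma+\va'),\qquad |f|\lesssim\mu^{n-2}.
\end{equation}

Consider a small fixed annulus around $a_i$, $i\in S$. There both $v_A$ and $v_S$ solve $-\Delta v=v^p$ and are $O(\mu^\gamma)$. By Lemma~\ref{split}, \eqref{sig} and \eqref{Q}, their difference is $O(\sigma_{S'})=O(\mu^{-\gamma}\va')$. Elliptic estimates give the same bounds in $C^1$ on a smaller annulus. Computing \eqref{poh} on a sphere in that annulus, we obtain
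\[
|P_{ij}(v_S)-P_{ij}(v_A)|\lesssim\va',\qquad |P_{ij}(v_A)|\lesssim\Gamma/\mu\qquad(0\le j\le n).
\]
By \eqref{grad} and Proposition~\ref{interior}, $|f|\lesssim\Gamma/\mu+\va'$. Combining this with \eqref{tof}, we find
\[
|f|\lesssim\min\{\mu^{n-2},\,\Gamma/\mu\}+\va'\le\Gamma^{\frac{n-2}{n-1}}+\va' .
\]
In view of \eqref{bdry} and \eqref{tof}, $|I(u)-E|\lesssim\Gamma^\theta$. This proves \eqref{LS}.\qed

\subsection{Optimality of the exponent}

Let $u_\infty>0$ be nondegenerate, so that $\psi_0$ and $z$ are absent. Fix $\bar a\in\pa\Omega$ with inner normal $e_n$, and let $b=\pa_nu_\infty(\bar a)>0$. For $t\to0^+$ and $\kappa>0$, take one bubble with
\[
a_1=\bar a+te_n,\qquad \mu_1^\gamma=\kappa t^{n-1}.
\]
Then $H_1=\kappa^2t^n$ and $Q_{10}\asymp\kappa t^n$. Put $v=v_{\{0,1\}}$ and $f_t(\kappa)=I(v)-I(u_\infty)-E_0$. As in Section~\ref{s4},
\[
t^{-1}v(\bar a+ty)\to by_n+c_0\kappa\big(|y-e_n|^{2-n}-|y+e_n|^{2-n}\big)
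\]
in $C^1$ on compact subsets of $\{y_n>0\}\setminus\{e_n\}$. Let $\kappa_*=2^{n-2}b/c_0$. By \eqref{mass}, locally uniformly in $\kappa>0$,
\[
P_{10}(v)=t^n\big(C_*\kappa(\kappa_*-\kappa)+o(1)\big),\qquad P_{1j}(v)=O(t^{n-1})\quad(j\ge1),
\]
where $C_*>0$. Lemmas~\ref{split} and \ref{single} give $f_t(\kappa)=O(\kappa t^n)$ when $\kappa\to0$. Integrating \eqref{grad} in $\kappa$, we conclude that
\[
t^{-n}f_t(\kappa)\to-\gamma^{-1}C_*\big(\kappa_*\kappa-\kappa^2/2\big)
\]
locally uniformly.

By the intermediate value theorem, there are $\kappa=\kappa(t)\to\kappa_*$ with $P_{10}(v)=0$. For this choice $f_t\asymp-t^n$. The rescaled $v$ converges uniformly to $U$ on the support of $\psi$, and the matrix $\int\chi Z_jZ_k$ is invertible. Therefore \eqref{poh} gives
\[
\Gamma(v)\lesssim|\bc|\lesssim|P_{10}(v)|+\mu_1\sum_{j\ge1}|P_{1j}(v)|\lesssim\mu_1t^{n-1}\asymp t^{n/\theta}.
\]
Let $u=v/\|v\|_{L^{p+1}}$. The function $\tilde u$ in \eqref{YI} is $(1+O(\Gamma(v)))v$. Thus $\Gamma(\tilde u)\lesssim\Gamma(v)$ and $I(\tilde u)=I(v)+O(\Gamma(v)^2)$. It follows that
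\[
|Y_\Omega(u)-r|\asymp t^n,\qquad \|Y_\Omega'(u)\|_{H^{-1}}\lesssim t^{n/\theta}.
\]
So \eqref{LS} fails for every exponent larger than $\theta$.

It remains to exhibit a nondegenerate solution. For large $m>0$, let $\varphi$ solve
\[
-\varphi''+\gamma^2\varphi=\varphi^p,\qquad \varphi(0)=m,\qquad \varphi'(0)=0,
\]
and let $\pm L$ be its first zeros. Then $L\to0$ as $m\to\infty$, and $|x|^{-\gamma}\varphi(\log|x|)$ is a positive solution on the annulus $e^{-L}<|x|<e^L$. It is degenerate exactly when the Dirichlet operator $-\pa^2+\gamma^2-p\varphi^{p-1}$ on $(-L,L)$ has an eigenvalue $-l(l+n-2)$ with $l\in\mathbb Z_{\ge0}$. The second eigenfunction is odd, and $-\varphi'$ is a solution of the linearized equation that is positive on $(0,L]$. Hence the second eigenvalue is positive. The first eigenvalue is continuous in $m$, and testing with $\varphi$ shows that it is at most $-(p-1)(\pi/2L)^2$. It therefore tends to $-\infty$, and for suitable $m$ it avoids all the numbers $-l(l+n-2)$. This completes the proof of Theorem~\ref{main}.\qed

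\end{document}
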